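\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\xx}{{\mathbf x}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\ww}{{\mathbf w}}
\newcommand{\oo}{{\mathbf o}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\title[Explicit RIP matrices with many columns]
{Explicit RIP matrices beyond the square-root barrier with superpolynomially many columns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in time polynomial in $N$, matrices of size $n\times N$ with entries $\pm1/\sqrt n$ which satisfy the Restricted Isometry Property (RIP) of order $n^{1/2+\eps}$ with constant $n^{-\eps}$, where $N=n^A$ and $\eps=(2A)^{-O(A)}$. The result is uniform in $A$. It passes the barrier $k=O(n^{1/2})$ for all $N\le n^{c\log\log n/\log\log\log n}$, whereas the theorem of Bourgain, Dilworth, Ford, Konyagin and Kutzarova requires $N\le n^{1+\eps_0}$. The proof combines Parvaresh--Vardy codes with two new systems of unit vectors. The first has small mean inner product on every dense subset, and the second has a Gram matrix of small norm on every large subset.
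\end{abstract}

\maketitle

\section{Introduction}

Let $1\le k\le n\le N$ and $0<\delta<1$. An $n\times N$ matrix $\Phi$ has the Restricted Isometry Property (RIP) of order $k$ with constant $\delta$ if
\be\label{RIP}
(1-\delta)\|\xx\|_2^2\le\|\Phi\xx\|_2^2\le(1+\delta)\|\xx\|_2^2
\ee
whenever $\xx$ has at most $k$ nonzero coordinates. Our matrices are real, so it is enough to check \eqref{RIP} for real $\xx$. Such matrices permit stable recovery of sparse signals \cite{CRT}. For fixed $\delta$, a random sign matrix has RIP of order\footnote{We write $a\ll b$ or $b\gg a$ for $a=O(b)$. From Theorem \ref{thmRIP} onward, all implied constants are absolute.} $k\gg n/\log(2N/n)$ with high probability \cite{BDDW}. Thus the order depends only logarithmically on the number of columns.

Much less is known about \emph{explicit} matrices, by which we mean matrices produced by a deterministic algorithm in time $N^{O(1)}$; see \cite{Tao}. Constructions with small coherence, such as DeVore's \cite{D}, allow very large $N$, but the coherence bound cannot give an order exceeding $O(\sqrt n)$ when $N\ge 2n$. Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite[Theorem 1]{BDFKK} were the first to pass this barrier. For a small $\eps_0>0$ they obtained order $\lfloor n^{1/2+\eps_0}\rfloor$ and constant $n^{-\eps_0}$, provided that
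\be\label{oldrange}
n\le N\le n^{1+\eps_0}.
\ee
The value of $\eps_0$ was improved in \cite{Mix} and \cite{FKS}, the latter paper reaching about $10^{-7}$. Recently K\"ummerle and Mixon \cite{KM} obtained order $n^{2/3-o(1)}$ with $N/n\to\infty$, by selecting columns from a frame of about $n^{4/3}$ vectors. We know of no published construction that passes the barrier when, say, $N=n^2$. At the other extreme, when $n$ is a power of $\log N$, Gamarnik \cite{Gam} showed that such a construction would yield explicit Ramsey graphs.

We replace \eqref{oldrange} by a range in which $N$ may exceed every fixed power of $n$.

\begin{thm}\label{thmRIP}
There are effective absolute constants $c_0,C_0,n_0>0$ with the following property. Let $n_0\le n\le N$, put $A=\log N/\log n$, and suppose that
\be\label{range}
A\log(2A)\le c_0\log\log n.
\ee
Then there is an explicit $n\times N$ matrix with entries $\pm1/\sqrt n$ which has RIP of order $\lfloor n^{1/2+\eps}\rfloor$ with constant $n^{-\eps}$, where
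$$
\eps=(2A)^{-C_0A}.
$$
The exponent in the running time does not depend on $A$.
\end{thm}

If $C_0A\log(2A)\le\frac12\log\log n$, then $\eps\ge(\log n)^{-1/2}$. This gives the following.

\begin{cor}\label{super}
For some $c>0$, all large $n$ and
$$
n\le N\le n^{c\log\log n/\log\log\log n},
$$
there is an explicit $n\times N$ RIP matrix of order $\lfloor\sqrt n\,e^{\sqrt{\log n}}\rfloor$ with constant $e^{-\sqrt{\log n}}$.
\end{cor}

\begin{remark}
One would like to have Theorem \ref{thmRIP} with $\eps$ independent of $A$, and ultimately with order $n/(\log N)^{O(1)}$. We prove neither statement. The decay of $\eps$ comes from Section \ref{SecLarge}, where each tensor factor must outweigh all the preceding ones. When $N=n^{1+o(1)}$, the exponent in \cite{KM} is much better than ours.
\end{remark}

Each of our columns is a concatenation, over the elements $s$ of a finite field, of tensor products of three vectors. The first factor records the value of a polynomial at $s$, as in \cite{D}. It divides any set of columns into mutually orthogonal cells. The second factor (Lemma \ref{mean}) deals with small cells. Its inner products have mean absolute value much smaller than their root mean square. That absolute values alone can pass the square-root barrier was shown in \cite{KM}. The third factor (Lemma \ref{large}) deals with large cells. A column lies in a large cell for only a few $s$, so there we need only an upper bound for the norm of the Gram matrix. The codes of Parvaresh and Vardy \cite{PV}, analyzed as by Guruswami, Umans and Vadhan \cite{GUV}, show that the remaining cases are rare. No sum-product estimates are needed.

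Section \ref{SecCon} contains the construction and reduces Theorem \ref{thmRIP} to three lemmas. After some preliminaries in Section \ref{SecTools}, these are proved in Sections \ref{SecMean}--\ref{SecMain}.

\section{Construction of the matrix in Theorem \ref{thmRIP}}\label{SecCon}

A \emph{sign vector} in $\RR^t$ is a vector with all entries $\pm t^{-1/2}$. Tensor products of sign vectors are sign vectors. So is $q^{-1/2}\bigoplus_{s=1}^q\vv_s$, the normalized concatenation of $q$ sign vectors of equal length. For a finite family of vectors $(\ww_X)_{X\in S}$ let
$$
\cK(\ww_X:X\in S)=\max_{\|\xx\|_2=1}\Big\|\sum_{X\in S}x_X\ww_X\Big\|_2^2
$$
be the norm of its Gram matrix. We write $\cK(S)$ when the vectors are understood.

\begin{lem}\label{mean}
Let $a$ be a sufficiently large multiple of $10$ and let $T$ be a positive multiple of $200a$. Put
\be\label{meanpar}
r=2^{a/10},\qquad Q=2^{2arT},\qquad\tau=2^{aT},\qquad\alpha=\frac{10^{-5}}{\log a}.
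\ee
In time $Q^{O(1)}$ one can construct sign vectors $\vv_y\in\RR^\tau$, $y\in\FF_Q$, such that
$$
\sum_{y,y'}p(y)p'(y')|\langle\vv_y,\vv_{y'}\rangle|\le2^{-T/20}\tau^{-1/2}
$$
for all functions $p,p':\FF_Q\to[0,Q^{\alpha-1}]$ with $\sum p\le1$ and $\sum p'\le1$.
\end{lem}

\begin{lem}\label{large}
Let $L\ge10$, $d\ge7$, $b$ and $m$ be positive integers, let $P=2^b$, and let $\tau$ be a power of $2$. Assume that
\be\label{largehyp}
bd\ge L,\qquad L^{10d}\le\tau,\qquad\tau^{2^{11d}}\le P,\qquad\max(m,P^{14})\le2^L.
\ee
In time $2^{O(L)}$ one can construct an integer $t\le P^{1/100}$ and sign vectors $\ww_{\kappa,X}\in\RR^{tm}$, for $\kappa\in\{0,1\}^{14b}$ and $X\in\{0,1\}^L$, such that, with $\mu=(tm)^{-1/2}$,
\begin{itemize}
\item[(a)] $|\langle\ww_{\kappa,X},\ww_{\kappa',X'}\rangle|\le Lm^{-1/2}$ if $X\ne X'$;
\item[(b)] $|\langle\ww_{\kappa,X},\ww_{\kappa',X'}\rangle|\le L^d\mu$ if $X\ne X'$ and $\kappa\ne\kappa'$;
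\item[(c)] $\cK(\ww_{\kappa,X}:X\in S)\le|S|\mu/\tau+P^2$ for every $\kappa$ and every $S\subset\{0,1\}^L$.
\end{itemize}
\end{lem}

We now choose the parameters. Let $C_1$ be a large absolute constant, and take $c_0$ small and $n_0$ large in terms of $C_1$. Put
$$
L=\lceil\log_2N\rceil,\qquad d=\lceil C_1A\log(2A)\rceil,\qquad a=200d,\qquad r=2^{20d}.
$$
By \eqref{range}, $2^{21d}\le(\log_2n)^{1/2}$. Let $T$ be the largest multiple of $200a$ not exceeding $(\log_2n)/(40ar)$, and define $Q,\tau,\alpha$ by \eqref{meanpar}. Then
\be\label{Qsize}
T\ge2^{-21d}\log_2n,\qquad n^{1/40}\le Q\le n^{1/20}.
\ee
Set
$$
\Delta=2^{T/100},\qquad b=\Big\lfloor\frac{\alpha\log_2Q}{72}\Big\rfloor,\qquad P=2^b.
$$

Let us check \eqref{largehyp}. We have $b\gg(\log n)/\log d$ and $L\ll A\log n$, so $bd\ge L$ if $C_1$ is large. Next, $\log\Delta\gg\sqrt{\log n}$ and $d\log L\ll(\log\log n)^2$, so $L^{10d}\le\Delta\le\tau$. Also $b/\log_2\tau\ge\alpha r/72\ge2^{11d}$, and $P^{14}\le Q\le2^L$. The integer $t$ produced in the proof of Lemma \ref{large} depends only on $\tau$ and $d$. We may therefore put
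$$
m=\Big\lfloor\frac n{Q^2\tau t}\Big\rfloor,\qquad n'=Q^2\tau tm .
$$
For later use we record that
\be\label{hier}
L^{10d}\le\Delta,\quad\Delta^{100}\le\tau,\quad\max(\tau,t)^{100}\le P,\quad P^{72}\le Q^\alpha .
\ee
In particular, $0\le n-n'\le Q^3\le n^{0.15}$ and $n^{0.85}/2\le m\le2^L$.

Given a power $q$ of $2$, fix an irreducible polynomial $E\in\FF_q[Y]$ of degree $L$. The field and the polynomial can be found deterministically in time $(L\log q)^{O(1)}$ \cite{Sh}. For $X\in\{0,1\}^L$ and $h\ge1$ define elements of $\FF_q[Y]$ by
\be\label{fX}
f_X=\sum_{i=1}^LX_iY^{i-1},\qquad f_X^{[h]}=f_X^h\bmod E.
\ee
Here we take $q=Q$, $h_1=Q/P^4$ and $h_2=Q/P^{18}$, and we write the elements of $\FF_Q$ as binary strings. For $s\in\FF_Q$ let
$$
\kappa_s(X)=\text{the first $14b$ bits of }f_X^{[h_1]}(s),\qquad y_s(X)=f_X^{[h_2]}(s).
$$
Let $(\mathbf e_\phi)_{\phi\in\FF_Q}$ be the Walsh basis, an orthonormal basis of $\RR^Q$ consisting of sign vectors. Define
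\be\label{columns}
\uu_X^s=\mathbf e_{f_X(s)}\otimes\vv_{y_s(X)}\otimes\ww_{\kappa_s(X),X},\qquad
\uu_X=Q^{-1/2}\bigoplus_{s\in\FF_Q}\uu_X^s\in\RR^{n'}.
\ee
Let $\Phi'$ be the matrix whose columns are the first $N$ vectors $\uu_X$. To obtain $\Phi$, multiply $\Phi'$ by $\sqrt{n'/n}$ and append $n-n'$ rows with all entries $1/\sqrt n$. The whole construction takes time $N^{O(1)}$.

The main lemma says that every set of columns of the required size becomes almost orthonormal after a few of them are deleted.

\begin{lem}\label{main}
If $S\subset\{0,1\}^L$ and $|S|\le\Delta\sqrt n$, then there is a set $S^*\subset S$ with $|S^*|\le Q^2$ such that
$$
\Big\|\sum_Xx_X\uu_X\Big\|_2^2=1+O(\Delta^{-3})
$$
for every unit vector $\xx$ supported on $S\setminus S^*$.
\end{lem}

\begin{proof}[Deduction of Theorem \ref{thmRIP}]
Let $k=\lfloor\Delta\sqrt n\rfloor\le n^{0.51}$ and $|S|\le k$, and let $G$ be the Gram matrix of $(\uu_X)_{X\in S}$. By Lemma \ref{large}(a), the entries of $G-I$ have modulus at most $Lm^{-1/2}$. Hence the part of $G-I$ lying in a row or column indexed by $S^*$ has Hilbert--Schmidt norm at most
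$$
(2Q^2k)^{1/2}Lm^{-1/2}\le2Ln^{-0.12}\le\Delta^{-3}.
$$
Together with Lemma \ref{main}, this gives $\|G-I\|\ll\Delta^{-3}$. For a $k$-sparse unit vector $\xx$ we get
$$
\|\Phi\xx\|_2^2=\frac{n'}n\|\Phi'\xx\|_2^2+\frac{n-n'}n\Big(\sum_Xx_X\Big)^2=1+O(\Delta^{-3}+kn^{-0.85}).
$$
So $\Phi$ has RIP of order $k$ with constant $1/\Delta$. Finally, \eqref{Qsize} gives $\Delta\ge n^{2^{-22d}}$, and $2^{-22d}\ge(2A)^{-C_0A}$ for a suitable $C_0$.
\end{proof}

\section{Some tools from linear algebra and coding theory}\label{SecTools}

The quantity $\cK(S)$ is also the norm of $\sum_{X\in S}\ww_X\ww_X^{\mathsf T}$. So for unit vectors
\be\label{subadd}
\cK(S_1\cup S_2)\le\cK(S_1)+\cK(S_2),\qquad\cK(S)\le|S|.
\ee
If the $\vv_X$ are unit vectors, then summing over their coordinates shows that
\be\label{tensor}
\cK(\vv_X\otimes\ww_X:X\in S)\le\cK(\ww_X:X\in S).
\ee
For a symmetric matrix $(H_{XX'})$ with nonnegative entries we have
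\be\label{schur}
\sum_{X,X'}|x_Xx_{X'}|H_{XX'}\le\sum_Xx_X^2\sum_{X'}H_{XX'}.
\ee

The next lemma is a standard application of the method of conditional expectations (see \cite{AS}).

\begin{lem}\label{signs}
Let $L\ge10$ and $D\le2^L$. Given at most $2^{6L}$ vectors $\mathbf a\in\{0,\pm1\}^D$, one can find in time $2^{O(L)}$ a vector $\sigma\in\{\pm1\}^D$ with $|\langle\sigma,\mathbf a\rangle|\le L\|\mathbf a\|_2$ for all of them.
\end{lem}

\begin{proof}
By Hoeffding's inequality, the expected number of inequalities violated by a random $\sigma$ is at most $2^{6L+1}e^{-L^2/2}<1$. Choose the coordinates in turn, keeping the conditional expectation below $1$. It can be computed exactly from binomial coefficients.
\end{proof}

The following is the list recovery property of Parvaresh--Vardy codes. We include the short argument, which is taken from \cite{PV,GUV}.

\begin{lem}\label{PVlem}
Let $L,h\ge2$ and $g\ge1$ be integers. With the notation \eqref{fX}, put
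$$
z_s(X)=\big(f_X(s),f_X^{[h]}(s),\dots,f_X^{[h^{g-1}]}(s)\big)\in\FF_q^g\qquad(s\in\FF_q).
$$
If $B\subset\FF_q^{g+1}$ and $|B|<h^{g+1}$, then fewer than $h^g$ strings $X$ satisfy $(s,z_s(X))\in B$ for more than $gLh$ values of $s$.
\end{lem}

\begin{proof}
Some nonzero polynomial $R(Y,Z_1,\dots,Z_g)$, of degree less than $h$ in each variable, vanishes on $B$. Since $E$ has no root in $\FF_q$, we may divide by a power of $E(Y)$ and assume that $E\nmid R$. The polynomial $R(Y,f_X,\dots,f_X^{[h^{g-1}]})$ has degree at most $gLh$, so it is zero for each string in question. For such a string, $f_X$ is a root of $R(Y,Z,Z^h,\dots,Z^{h^{g-1}})$, regarded as a polynomial in $Z$ over the field $\FF_q[Y]/(E)$. This polynomial is nonzero and has degree less than $h^g$.
\end{proof}

On any finite field of characteristic $2$, we write $\chi(x)=(-1)^{\operatorname{Tr}x}$, where $\operatorname{Tr}$ is the trace to $\FF_2$.

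\section{Vectors with small mean inner product}\label{SecMean}

In this section we prove Lemma \ref{mean}. The mean modulus of a Gaussian variable is less than its standard deviation, and a tensor product with $T$ factors gains this constant $T$ times. The difficulty is to retain the gain on all sets of density $Q^{-\alpha}$.

Let $M=2^a$. Let $V_q$ be the space of polynomials over $\FF_M$ of degree less than $q$, and for a polynomial $y$ put
$$
Z(y)=M^{-1/2}\sum_{x\in\FF_M}\chi(y(x)).
$$
In this section, expectations and norms of functions refer to uniform probability measures, and $y,y'$ are independent. Let $\gamma_e$ be the $2e$-th moment of $M^{-1/2}$ times a sum of $M$ independent random signs. Then $\gamma_e\le(2e-1)!!$, and $\gamma_e\to(2e-1)!!$ as $M\to\infty$ for fixed $e$.

\begin{lem}\label{moments}
Let $e,q$ be positive integers with $4e\le q\le M^{1/8}$. Let $f,g:V_q\to[0,M^{q/32}]$ have mean at most $1$. Then for every polynomial $y^0$,
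$$
\big|\EE f(y)g(y')Z(y+y'+y^0)^{2e}-\gamma_e\,\EE f\,\EE g\big|\le(2e-1)!!\,M^{-1/4}.
$$
\end{lem}

\begin{proof}
For $I\subset\FF_M$ let $\chi_I(y)=\prod_{x\in I}\chi(y(x))$ and $\hat f(I)=\EE f\chi_I$. Expanding the power, we find
$$
Z^{2e}=\gamma_e+\sum_{j=2}^{2e}\gamma_{e,j}\sum_{|I|=j}\chi_I,\qquad0\le\gamma_{e,j}\le(2e)^j(2e-1)!!\,M^{-j/2},
$$
with $\gamma_{e,j}=0$ for odd $j$. Indeed, consider a sequence of length $2e$ in which exactly the elements of $I$ occur an odd number of times. It can be formed by choosing a position for each element of $I$, pairing the other positions, and giving a value to each pair.

Fix $2\le j\le2e$ and put $W=\sum_{|I|=j}\hat f(I)^2$ and $F=\sum_{|I|=j}\hat f(I)\chi_I$. Let $p$ be the largest even integer with $pj\le q$, so that $p\ge2$ and $p\ge q/(2j)$. Bonami's inequality \cite{Bon} states that $\|F\|_p\le(p-1)^{j/2}\|F\|_2$ for a polynomial $F$ of degree $j$ in independent random signs. It applies here because any $q$ of the signs $\chi(y(x))$ are independent and $pj\le q$. By H\"older's inequality,
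$$
W=\EE fF\le\|f\|_\infty^{1/p}\|F\|_p\le M^{j/16}q^{j/2}W^{1/2}\le M^{j/8}W^{1/2}.
$$
Thus $W\le M^{j/4}$, and the same holds for $g$. By the Cauchy--Schwarz inequality, the quantity to be estimated is at most
\[
(2e-1)!!\sum_{j\ge2}(2eM^{-1/4})^j\le(2e-1)!!\,M^{-1/4}.\qedhere
\]
\end{proof}

Given $q$ and $\Psi:\RR\to[0,\infty)$, call a number $\eta$ \emph{admissible} if
$$
\EE f(y)g(y')\Psi(Z(y+y'+y^0))\le\eta
$$
for all $f,g,y^0$ as in Lemma \ref{moments}.

\begin{lem}\label{product}
Suppose that $0\le\Psi\le H$ and that $\eta$ is admissible. Let $\Lambda>1$, and define $\theta$ by $M^{q\theta/32}=\Lambda$. For all nonnegative functions $f,g$ on $V_q^J$ and all polynomials $y_1^0,\dots,y_J^0$,
$$
\EE f(y)g(y')\prod_{i=1}^J\Psi(Z(y_i+y_i'+y_i^0))\le\Big(\eta+\frac{2H}\Lambda\Big)^J\|f\|_{1+\theta}\|g\|_{1+\theta}.
$$
\end{lem}

\begin{proof}
Let $J=1$ and $\|f\|_{1+\theta}=\|g\|_{1+\theta}=1$. Write $f=f_1+f_2$, where $f_2$ is the restriction of $f$ to the set on which $f>M^{q/32}$, and split $g$ in the same way. Then $\EE f,\EE g\le1$ and $\EE f_2,\EE g_2\le1/\Lambda$. The assertion follows from
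$$
f(y)g(y')\le f_1(y)g_1(y')+f_2(y)g(y')+f(y)g_2(y').
$$
For $J>1$, apply this case in the last coordinate. Then apply the induction hypothesis to the $L_{1+\theta}$ norms of $f$ and $g$ in that coordinate.
\end{proof}

Lemma \ref{product} with $H=\sqrt M$ would give Lemma \ref{mean} with $\alpha$ of order $1/a$, which is too small for the condition $bd\ge L$. We therefore control the large values of $Z$ separately, by means of an outer code.

\begin{proof}[Proof of Lemma \ref{mean}]
Put $T'=T/(200a)$ and $r'=200ar$. Then $r'\le M^{1/8}$ for large $a$, and
\be\label{halves}
|V_r|^T=|V_{r'}|^{T'}=Q^{1/2}.
\ee
Identify $V_{r'}$ with a field $\KK$ of the same cardinality. We need linear forms $\lambda_1,\dots,\lambda_T$ on $\KK^{T'}$ such that no nonzero vector is annihilated by $2T'$ of them. For random forms, the expected number of offending vectors is at most $2^T|\KK|^{-T'}<1$. Choosing the forms one at a time by conditional expectations (compare \cite{PR}), we find them in time $Q^{O(1)}$. Any $2T'$ of these forms contain a basis of the dual space. Let $\mathcal I$ be the family of sets $I\subset\{1,\dots,T\}$ for which $(\lambda_i)_{i\in I}$ is a basis.

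By \eqref{halves} we may identify $\FF_Q$ with the set of pairs $(\xi,\zeta)\in V_r^T\times\KK^{T'}$. Regarding $\lambda_i(\zeta)$ as a polynomial, define
$$
\vv_{(\xi,\zeta)}=\bigotimes_{i=1}^TM^{-1/2}\Big(\chi\big(\xi_i(x)+\lambda_i(\zeta)(x)\big)\Big)_{x\in\FF_M}.
$$
Then $\langle\vv_{(\xi,\zeta)},\vv_{(\xi',\zeta')}\rangle=\tau^{-1/2}\prod_iZ_i$, where $Z_i=Z(\xi_i+\xi_i'+\lambda_i(\zeta)+\lambda_i(\zeta'))$.

Let $\Psi_1(z)=\min(|z|,100a)$, and let $\Psi_2$ be the indicator function of $|z|>100a$. Always $|Z_i|\le\sqrt M$. If at least $2T'$ indices satisfy $|Z_i|>100a$, then they contain a member of $\mathcal I$. Hence
\be\label{split}
\prod_{i=1}^T|Z_i|\le M^{T'}\prod_{i=1}^T\Psi_1(Z_i)+M^{T/2}\sum_{I\in\mathcal I}\prod_{i\in I}\Psi_2(Z_i).
\ee
Put $f=Qp$ and $g=Qp'$. These functions have mean at most $1$ and are bounded by $Q^\alpha$. Suppose that $(q,J)$ is $(r,T)$ or $(r',T')$, and that $\theta,\Lambda$ are related as in Lemma \ref{product}. Then \eqref{halves} gives
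\be\label{norms}
\|f\|_{1+\theta}\|g\|_{1+\theta}\le Q^{2\alpha\theta}=\Lambda^{128\alpha J}.
\ee

Consider the first term of \eqref{split}. For real $z$,
$$
\frac{1+z^2}2-|z|=\frac{(1-z^2)^2}{2(1+|z|)^2}\ge\frac{(1-z^2)^2}{4(1+z^2)}\ge\frac{(1-z^2)^2(11-z^2)}{144}.
$$
So $|z|$ is majorized by an even polynomial of degree $6$ whose mean under the standard Gaussian law is $1-12/144=11/12$. By Lemma \ref{moments} with $e=1,2,3$, the number $0.93$ is admissible for $\Psi_1$ and $q=r$ when $a$ is large. Fix $\zeta,\zeta'$ and apply Lemma \ref{product} in the variables $\xi,\xi'$, with $\Lambda=10^4a$. Then average over $\zeta,\zeta'$, using Jensen's inequality and \eqref{norms}. This gives
$$
\EE fg\prod_{i=1}^T\Psi_1(Z_i)\le\big(0.95\,(10^4a)^{128\alpha}\big)^T\le\big(0.95\cdot2^{1/200}\big)^T.
$$

For the second term take $q=r'$ and $e=1000a^2$. By Lemma \ref{moments}, the number $2(2e)^e(100a)^{-2e}=2\cdot5^{-e}$ is admissible for $\Psi_2$. For $I\in\mathcal I$, the map $\zeta\mapsto(\lambda_i(\zeta))_{i\in I}$ is a bijection onto $V_{r'}^{T'}$. Fix $\xi,\xi'$, apply Lemma \ref{product} in these variables with $\Lambda=5^e$, and average as before. We obtain
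$$
\EE fg\prod_{i\in I}\Psi_2(Z_i)\le\big(4\cdot5^{-e+128\alpha e}\big)^{T'}\le2^{-eT'}=2^{-5aT}.
$$
Since $M^{T'}=2^{T/200}$ and $|\mathcal I|\le2^T$, it follows that
\[
\EE fg\prod_{i=1}^T|Z_i|\le\big(0.95\cdot2^{1/100}\big)^T+2^{-T}\le2^{-T/20}.\qedhere
\]
\end{proof}

\section{An upper estimate for large sets of vectors}\label{SecLarge}

Here we prove Lemma \ref{large}. The basic ingredient is the frame attached to an elliptic quadric. It is the analogue in characteristic $2$ of the frame used in \cite{KM}.

\begin{lem}\label{ovoid}
Let $u$ be a power of $2$. There are sign vectors $\oo_z$, $z\in\FF_u^4$, of length $(u-1)(u^2+1)$, computable in time $u^{O(1)}$, such that for all $W_z\ge0$,
$$
\sum_{z,z'}W_zW_{z'}|\langle\oo_z,\oo_{z'}\rangle|\le2\sum_zW_z^2+2u^{-2}\Big(\sum_zW_z\Big)^2.
$$
\end{lem}

\begin{proof}
An elliptic quadric in projective $3$-space over $\FF_u$ has $u^2+1$ points, and each plane contains $1$ or $u+1$ of them (see \cite{Hir}). Let $\Omega\subset\FF_u^4$ be the set of nonzero vectors representing these points, and put $\oo_z=|\Omega|^{-1/2}(\chi(z\cdot\omega))_{\omega\in\Omega}$. If $z\ne0$ and the plane $z^\perp$ contains $i$ points of the quadric, then
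$$
\sum_{\omega\in\Omega}\chi(z\cdot\omega)=ui-(u^2+1)\le u-1.
$$
So $G_{zz'}=\langle\oo_z,\oo_{z'}\rangle\le u^{-2}$ for $z\ne z'$. Therefore $|G_{zz'}|\le2u^{-2}-G_{zz'}$ off the diagonal, while $|G_{zz}|=2-G_{zz}$. It remains to note that $G$ is positive semidefinite.
\end{proof}

We use a tensor product of such frames, with signs attached to the prefixes of $X$. The logarithms of the dimensions grow geometrically, so that each factor outweighs the preceding ones. Similar geometric separations are used in constructions of randomness extractors; see, for example, \cite{Li}.

\begin{proof}[Proof of Lemma \ref{large}]
Divide $X\in\{0,1\}^L$ into $d$ consecutive blocks of length at most $b$, and let $X_{\le l}$ consist of the first $l$ blocks. An \emph{$l$-class} of a set of strings is a maximal subset on which $X_{\le l}$ is constant. Thus $d$-classes are singletons.

For $1\le l<d$ put
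$$
q_l=\tau^{100\cdot512^{l-1}},\qquad t_l=(q_l^4-1)(q_l^8+1),\qquad n_l=q_lt_l,
$$
and let $t=n_1\cdots n_{d-1}$. Then $q_l^{12}/2\le t_l\le q_l^{12}$ and $t\le\tau^{2^{9d}}$. By \eqref{largehyp},
\be\label{tsmall}
t^{d+4}\le P^{1/100}.
\ee

Fix $l$ and write $q=q_l$. Let $z_s(X)\in\FF_q^{16}$ be as in Lemma \ref{PVlem}, with $g=16$ and $h=\lfloor q^{8/17}\rfloor+1$. Identify $\FF_q^{16}$ with $\FF_u^4$, where $u=q^4$. To each pair $\pi=(\kappa,X_{\le l})$ we attach a sign pattern $\sigma_\pi=(\sigma_{\pi,s})_{s\in\FF_q}$ with $\sigma_{\pi,s}\in\{\pm1\}^{t_l}$. Using coordinatewise multiplication, set
$$
\ww^{l,s}_{\kappa,X}=\sigma_{\pi,s}\,\oo_{z_s(X)},\qquad
\ww^l_{\kappa,X}=q^{-1/2}\bigoplus_{s\in\FF_q}\ww^{l,s}_{\kappa,X}.
$$
Choose the patterns one after another by Lemma \ref{signs}, so that
\be\label{flat}
|\langle\ww^l_{\kappa,X},\ww^l_{\kappa',X'}\rangle|\le Ln_l^{-1/2},\qquad
|\langle\ww^{l,s}_{\kappa,X},\ww^{l,s}_{\kappa',X'}\rangle|\le Lt_l^{-1/2}\quad(s\in\FF_q)
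\ee
whenever $(\kappa,X_{\le l})\ne(\kappa',X'_{\le l})$. Each choice is subject to at most $2^{6L}$ conditions. In the same way, choose sign vectors $\ww^d_X\in\RR^m$ whose pairwise inner products have modulus at most $Lm^{-1/2}$. Define
$$
\ww_{\kappa,X}=\ww^1_{\kappa,X}\otimes\cdots\otimes\ww^{d-1}_{\kappa,X}\otimes\ww^d_X.
$$
Properties (a) and (b) are immediate.

To prove (c), fix $\kappa$ and omit it from the notation. Put $\ell_l=m^{1/2}t^{d+3-l}$ for $1\le l\le d$. By (a) and \eqref{tsmall},
\be\label{crude}
\sum_{X'\in S'}|\langle\ww_X^d,\ww_{X'}^d\rangle|\le1+LPt^{d+2}\le P^{1.01}\qquad\text{if }|S'|\le P\ell_1.
\ee
For $l=d-1,\dots,1$ in turn, remove from what is left of $S$ all $l$-classes with at least $\ell_l$ elements, and call their union $S_l$. The remainder $S_0$ has at most $P\ell_1$ elements, so $\cK(S_0)\le P^{1.01}$ by \eqref{schur} and \eqref{crude}. In view of \eqref{subadd}, it suffices to show that
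\be\label{goal}
\cK(S_l)\le|S_l|\mu/\tau+2P^{1.01}\qquad(1\le l<d).
\ee

Fix $l$, and let $q$, $h$, $z_s$ be as above. Every $(l+1)$-class of $S_l$ has fewer than $\ell_{l+1}$ elements. Every $l$-class $C$ of $S_l$ therefore satisfies $\ell_l\le|C|\le P\ell_{l+1}$.

Call $X\in C$ \emph{heavy for $s$} if more than $q^{-7}|C|$ strings of $C$ have the same value of $z_s$ as $X$, and \emph{light for $s$} otherwise. For a given $C$, at most $q^8<h^{17}$ pairs $(s,z_s(X))$ arise from heavy strings. By Lemma \ref{PVlem}, all but $h^{16}\le t$ strings of $C$ are heavy for a proportion at most
\be\label{heavyprop}
16Lh/q\le32Lq^{-9/17}
\ee
of the elements $s\in\FF_q$. Delete the exceptions from every class, and call the resulting set $S_l'$. Then
\be\label{deleted}
\cK(S_l\setminus S_l')\le t|S_l|/\ell_l\le|S_l|\mu/(2\tau).
\ee

Let $\ww_X(s)$ be obtained from $\ww_X$ by replacing the factor $\ww_X^l$ with $\ww_X^{l,s}$. Let $\xx$ be a unit vector supported on $S_l'$. Denote by $\mathbf a_s$ and $\mathbf b_s$ the sums of $x_X\ww_X(s)$ over the light and the heavy strings, respectively. Then
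\be\label{ab}
\Big\|\sum_Xx_X\ww_X\Big\|_2^2=\EE_s\|\mathbf a_s+\mathbf b_s\|_2^2\le2\,\EE_s\|\mathbf a_s\|_2^2+2\,\EE_s\|\mathbf b_s\|_2^2.
\ee
We estimate the inner product in each of the first $l-1$ factors by $1$. If $X,X'$ lie in different $(l+1)$-classes, then the factors after the $l$-th contribute at most
$$
\beta=L^d(m\,n_{l+1}\cdots n_{d-1})^{-1/2}.
$$
On the other hand, the sum of $|\langle\ww_X(s),\ww_{X'}(s)\rangle|$ over all $X'$ in the $(l+1)$-class of $X$ is at most
\be\label{near}
1+L\ell_{l+1}m^{-1/2}\le\frac{2L\ell_l}{t\sqrt m}\le\beta q^{-7}\ell_l.
\ee

We begin with the light strings. Let $\xx_C$ be the restriction of $\xx$ to an $l$-class $C$, and let $\mathbf a_{s,C}$ be the corresponding part of $\mathbf a_s$. Let $W_z$ be the sum of $|x_X|$ over the light $X\in C$ with $z_s(X)=z$. Then
$$
\sum_zW_z^2\le q^{-7}|C|\,\|\xx_C\|_2^2,\qquad\Big(\sum_zW_z\Big)^2\le|C|\,\|\xx_C\|_2^2.
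$$
All strings of $C$ have the same sign pattern in the $l$-th factor. By Lemma \ref{ovoid}, \eqref{schur} and \eqref{near},
$$
\|\mathbf a_{s,C}\|_2^2\le\beta\sum_{z,z'}W_zW_{z'}|\langle\oo_z,\oo_{z'}\rangle|+\beta q^{-7}|C|\,\|\xx_C\|_2^2\le5\beta q^{-7}|C|\,\|\xx_C\|_2^2.
$$
Summing over $C$ by the triangle and Cauchy--Schwarz inequalities, we get
\be\label{lightbound}
\|\mathbf a_s\|_2^2\le5\beta q^{-7}|S_l|.
\ee

For the heavy strings, we use the second inequality of \eqref{flat} between different $l$-classes and \eqref{crude} within an $l$-class. Every row of the matrix $(|\langle\ww_X(s),\ww_{X'}(s)\rangle|)_{X,X'\in S_l}$ then has sum at most $2Lq^{-6}\beta|S_l|+P^{1.01}$. By \eqref{schur} and \eqref{heavyprop},
\be\label{heavybound}
\EE_s\|\mathbf b_s\|_2^2\le64L^2\beta q^{-13/2-1/34}|S_l|+P^{1.01}.
\ee

Finally,
$$
\beta q^{-13/2}\le L^d\mu\,(n_1\cdots n_{l-1})^{1/2}\le L^d\mu\,q^{13/1022}\le L^d\mu\,q^{1/68}.
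$$
Since $q\ge\tau^{100}$ and $\tau\ge L^{10d}$, the estimates \eqref{ab}, \eqref{lightbound} and \eqref{heavybound} yield
$$
\cK(S_l')\le140L^{d+2}q^{-1/68}\mu|S_l|+2P^{1.01}\le|S_l|\mu/(2\tau)+2P^{1.01}.
$$
With \eqref{deleted}, this proves \eqref{goal}.
\end{proof}

\section{The proof of Lemma \ref{main}}\label{SecMain}

We return to the notation of Section \ref{SecCon}. The symbols $\EE_s$ and $\PP_s$ now refer to a uniformly distributed $s\in\FF_Q$. Put $j=2\Delta(\tau tm)^{1/2}$. Since $n\le4n'$, and by \eqref{hier},
\be\label{jfacts}
|S|\le Qj,\qquad j\mu=2\Delta\tau^{1/2},\qquad jm^{-1/2}\le P^{0.1}.
\ee
For each $s$, divide $S$ into \emph{cells} according to the value of $f_X(s)$. Divide each cell into \emph{subcells} according to the value of $\kappa_s(X)$. Let $C_s(X)$ and $D_s(X)$ be the cell and the subcell containing $X$. Vectors $\uu_X^s$ from different cells are orthogonal. Two distinct polynomials $f_X$ agree at no more than $L-1$ points, so
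\be\label{avcell}
\EE_s|C_s(X)|\le1+(L-1)|S|/Q\le Lj\qquad(X\in S).
\ee
Call a subcell \emph{large} if it has at least $P^3j$ elements, and \emph{small} otherwise.

We define $S^*$ by two applications of Lemma \ref{PVlem} with $g=2$. For each $s$, at most $QP$ subcells have $j/P$ or more elements. Each of them corresponds to $Q/P^{14}$ possible values of $(f_X(s),f_X^{[h_1]}(s))$. This gives at most $Q^3P^{-13}<h_1^3$ points of $\FF_Q^3$. So, with fewer than $h_1^2$ exceptions, the strings $X\in S$ satisfy
\be\label{exc1}
\PP_s\big(|D_s(X)|\ge j/P\big)\le2LP^{-4}.
\ee

Next, fix $s$ and a cell $C$. For $y\in\FF_Q$, let $\nu(y)$ be the number of strings $X$ in the small subcells of $C$ with $y_s(X)=y$. There are at most $P^{14}$ subcells in $C$, so
\be\label{smalltotal}
\sum_y\nu(y)\le P^{17}j.
\ee
Call $y$ \emph{popular} if $\nu(y)>jQ^{\alpha-1}$. At most $P^{17}Q^{1-\alpha}$ values are popular. Put $p'(y)=0$ for popular $y$, and $p'(y)=\nu(y)/(|C|+j)$ otherwise. Call $y$ \emph{bad for $(s,C)$} if it is popular or if
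\be\label{baddef}
\sum_{y'}p'(y')|\langle\vv_y,\vv_{y'}\rangle|>\Delta^{-5}\tau^{-1/2}.
\ee
Fewer than $Q^{1-\alpha}$ values satisfy \eqref{baddef}, since otherwise the uniform distribution $p$ on these values would contradict Lemma \ref{mean}. Taking all $s$ and $C$ together, the bad values give at most $2P^{17}Q^{3-\alpha}<h_2^3$ points of $\FF_Q^3$, by \eqref{hier}. So, with fewer than $h_2^2$ exceptions, the strings $X\in S$ satisfy
\be\label{exc2}
\PP_s\big(y_s(X)\text{ is bad for }(s,C_s(X))\big)\le2LP^{-18}.
\ee
Let $S^*$ be the set of strings violating \eqref{exc1} or \eqref{exc2}. Then $|S^*|\le h_1^2+h_2^2\le Q^2$.

Let $\xx$ be a unit vector supported on $S\setminus S^*$, and let $\Phi_s$ be the matrix with columns $\uu_X^s$, $X\in S$. For each $s$ write $\xx=\xx_s^{(1)}+\xx_s^{(2)}+\xx_s^{(3)}$, where the three terms are the restrictions of $\xx$ to the following sets:
\begin{enumerate}
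\item the strings in large subcells;
\item the strings in small subcells for which $y_s(X)$ is bad;
\item the remaining strings.
\end{enumerate}

If $D$ is a large subcell, then $P^2\le|D|\mu/\tau$ by \eqref{jfacts} and \eqref{hier}. Hence Lemma \ref{large}(c) and \eqref{tensor} give $\cK(\uu_X^s:X\in D)\le2|D|\mu/\tau$. By \eqref{subadd}, the union of the large subcells of a cell $C$ has $\cK\le2|C|\mu/\tau$. Using the orthogonality of cells and \eqref{avcell}, we obtain
\be\label{part1}
\EE_s\|\Phi_s\xx_s^{(1)}\|_2^2\le\frac{2\mu}\tau\sum_Xx_X^2\,\EE_s|C_s(X)|\le4L\Delta\tau^{-1/2}.
\ee
Also $\EE_s\|\xx_s^{(1)}\|_2^2\le LP^{-3}$, by \eqref{avcell} and Markov's inequality.

For the second part, \eqref{exc2} gives $\EE_s\|\xx_s^{(2)}\|_2^2\le2LP^{-18}$. By \eqref{schur}, \eqref{smalltotal} and Lemma \ref{large}(a),
\be\label{part2}
\EE_s\|\Phi_s\xx_s^{(2)}\|_2^2\le\big(1+P^{17}jLm^{-1/2}\big)\,2LP^{-18}\le4L^2P^{-0.9}.
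\ee

For $X$ in the third set, let $R_s(X)$ be the sum of $|\langle\uu_X^s,\uu_{X'}^s\rangle|$ over the other strings $X'$ of that set. For the remaining $X$ put $R_s(X)=0$. Only strings $X'\in C_s(X)$ contribute to the sum, and their values $y_s(X')$ are not popular. For $X'\notin D_s(X)$ we use Lemma \ref{large}(b) and the failure of \eqref{baddef} at $y=y_s(X)$. For $X'\in D_s(X)$ we use Lemma \ref{large}(a). Thus
$$
R_s(X)\le L^d\mu\,\Delta^{-5}\tau^{-1/2}\big(|C_s(X)|+j\big)+Lm^{-1/2}\min\big(|D_s(X)|,P^3j\big).
$$
If $X\notin S^*$, then by \eqref{exc1} the last minimum has mean at most $3Lj/P$. By \eqref{avcell}, \eqref{jfacts} and \eqref{hier},
$$
\EE_sR_s(X)\le4L^{d+1}\Delta^{-4}+3L^2P^{-0.9}\le\Delta^{-3}.
$$
Now \eqref{schur} and the bounds for $\EE_s\|\xx_s^{(1)}\|_2^2$ and $\EE_s\|\xx_s^{(2)}\|_2^2$ show that
$$
\EE_s\|\Phi_s\xx_s^{(3)}\|_2^2=\EE_s\|\xx_s^{(3)}\|_2^2+O(\Delta^{-3})=1+O(\Delta^{-3}).
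$$
The right sides of \eqref{part1} and \eqref{part2} are at most $\Delta^{-6}$, by \eqref{hier}. The triangle inequality therefore gives
$$
\Big\|\sum_Xx_X\uu_X\Big\|_2=\big(\EE_s\|\Phi_s\xx\|_2^2\big)^{1/2}=1+O(\Delta^{-3}).
$$
This proves Lemma \ref{main}, and with it Theorem \ref{thmRIP}.\qed

\end{document}
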